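\documentclass[11pt]{amsart}

\usepackage{amsthm,amssymb,amsmath,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\n}{\mathfrak{n}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Zagier's Cusp Forms and Heegner Cycles]{Zagier's Cusp Forms and Heegner Cycles of Exponentially Large Discriminant}
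\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Zagier's cusp forms $f_{k,\Delta}$, and their twists by class group characters of the appropriate sign, are non-zero as soon as $k\gg\log^3\Delta$. The classical method reaches only $\Delta\ll k^2$. We also prove that these forms are linearly independent in an exponentially large range, and we deduce non-vanishing results for central $L$-values. For negative discriminants and odd $k\gg\log^3|\Delta|$, we show that the $h$ conjugates of a Heegner cycle of fixed level $N>1$ generate a group of rank $(1-o(1))h$. The proofs lower the weight to $2$, $4$, or $6$ modulo many primes of size $k^{1/3}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k\geq2$ and let $\mathscr{Q}_\Delta$ be the set of integral binary quadratic forms of a positive non-square discriminant $\Delta$. A function $\phi$ on $\mathscr{Q}_\Delta/\SL_2(\Z)$ gives rise to a cusp form
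\begin{equation}\label{fkd}
f_{k,\Delta,\phi}(\tau):=\frac{\Delta^{k-\frac12}}{2\pi}\sum_{Q\in\mathscr{Q}_\Delta}\phi(Q)Q(\tau,1)^{-k}
\end{equation}
of weight $2k$ for $\SL_2(\Z)$. The forms $f_{k,\Delta}:=f_{k,\Delta,1}$ go back to Zagier \cite{za}. They are the coefficients of the kernel function of the Shimura lift, through which Kohnen and Zagier \cite{kz1,ko} related them to central $L$-values. For $\Delta<0$, the same series define the meromorphic forms of Bengoechea \cite{ben}, whose residues at CM-points are the classes of Heegner cycles. L\"obrich \cite{lo} treated their weight $2$ analogues $f^*_{d,D,N}$, which have poles along twisted Heegner divisors. He proved that their coefficients are algebraic in genus $0$, where all divisors of degree $0$ are principal.\\

The most basic question about these objects is whether they are trivial: can the cusp form vanish, and can the Heegner cycle be torsion? The Fourier coefficients of $f_{k,\Delta}$ are series of Bessel functions, and for $\Delta$ up to about $k^2$ one can isolate a dominant term. This is the range in which Rankin \cite{ra} proved the non-vanishing of Poincar\'e series, and Das (\cite{das}, Proposition 4.11) that of the half-integral weight Poincar\'e series which lift to the $f_{k,\Delta}$. Our purpose is to answer both questions for discriminants as large as $\exp(ck^{1/3})$.

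If $\Delta$ is fundamental, then $\mathscr{Q}_\Delta/\SL_2(\Z)$ is the narrow class group. The \emph{sign} of a character of this group is its value on the class of the forms representing $-1$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following hold for every positive non-square discriminant $\Delta$ and every $k\geq C\log^3\Delta$.
\begin{itemize}
\item[(i)] If $k$ is even, then $f_{k,\Delta}\neq0$.
\item[(ii)] If $\Delta$ is fundamental and $\chi$ is any character of the narrow class group of sign $(-1)^k$, then $f_{k,\Delta,\chi}\neq0$.
\end{itemize}
\end{theorem}

\begin{remark}
For real characters the sign condition is necessary, since otherwise the terms of $Q$ and $-Q$ in \eqref{fkd} cancel.
\end{remark}

For a Hecke eigenform $f\in S_{2k}:=S_{2k}(\SL_2(\Z))$, let $L(f\times\chi,s)$ be the $L$-function of $f$ over $\Q(\sqrt\Delta)$ twisted by $\chi$, and let $L(f,D,s)$ be the quadratic twist by a fundamental discriminant $D$. Our first application is to their central values.

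\begin{corollary}\label{lval}
In the situation of Theorem \ref{main} (ii), some eigenform $f\in S_{2k}$ satisfies $L(f\times\chi,k)\neq0$. In particular, let $d$ and $D$ be coprime fundamental discriminants of sign $(-1)^k$ with $dD>1$. If $k\geq C\log^3(dD)$, then some eigenform $f\in S_{2k}$ satisfies
$$
L(f,d,k)L(f,D,k)\neq0.
$$
\end{corollary}

Thus a family whose size is a power of the logarithm of the conductor already contains a non-vanishing central value. To our knowledge, the method of moments requires the size to be a power of the conductor itself.\\

In a similar range, the $f_{k,\Delta}$ satisfy no short linear relations.

\begin{theorem}\label{indep}
There is an absolute constant $C$ with the following property. Let $\Delta_1,\dots,\Delta_r\leq\Lambda$ be distinct positive non-square discriminants, and let $k\geq C(r\log\Lambda)^6$ be even. Then $f_{k,\Delta_1},\dots,f_{k,\Delta_r}$ are linearly independent.
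\end{theorem}

For a fundamental discriminant $D>1$, all forms $f_{k,Dt^2}$ lie in the span of the eigenforms with $L(f,k)L(f,D,k)\neq0$ (see \cite{kz1}). For even $k$, there are therefore at least $\lfloor ck^{1/6}/\log(Dk)\rfloor$ such eigenforms, where $c>0$ is absolute.\\

We turn to negative discriminants. Let $\Delta<-4$ be fundamental, and let $K:=\Q(\sqrt\Delta)$ have class number $h$ and Hilbert class field $H$. Suppose that all primes dividing $N>1$ split in $K$, and choose an ideal $\n$ with $\mathcal{O}_K/\n\cong\Z/N\Z$. These data define a Heegner point $x\in X_0(N)(H)$ and, for $k>1$, a Heegner cycle $Z_k\in\CH^k(W_{k,H})\otimes\Q$ on a Kuga-Sato variety $W_k$ of dimension $2k-1$ (see Section \ref{4}). For a character $\chi$ of the class group, which we identify with $\Gal(H/K)$, we put
$$
x_\chi:=\sum_{\sigma\in\Gal(H/K)}x^\sigma\otimes\chi(\sigma)\quad\text{and}\quad Z_{k,\chi}:=\sum_{\sigma\in\Gal(H/K)}Z_k^\sigma\otimes\chi(\sigma).
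$$

\begin{theorem}\label{heeg}
There is a constant $C_N$, depending only on $N$, such that $Z_{k,\chi}\neq0$ in $\CH^k(W_{k,H})\otimes\Q(\chi)$ for every odd $k\geq C_N\log^3|\Delta|$, provided that
\begin{itemize}
\item[(i)] $\chi(\n)\neq1$, or
\item[(ii)] $\chi\neq1$ and $x_\chi$ has infinite order in $J_0(N)(H)\otimes\Z[\chi]$.
\end{itemize}
\end{theorem}

By Gross and Zagier \cite{gz}, condition (ii) is governed by central derivatives of $L$-functions of weight $2$. For genus characters, it is also the condition behind the transcendence of the coefficients of weight $2$ forms with Heegner poles (see Bruinier and Ono \cite{bo}). Condition (i) holds for almost all characters, which gives the following.

\begin{corollary}\label{rank}
For odd $k\geq C_N\log^3|\Delta|$, the $h$ cycles $Z_k^\sigma$ span a $\Q$-vector space of dimension at least
$$
\left(1-\frac{\log N}{\log(|\Delta|/4)}\right)h.
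$$
\end{corollary}

Schoen \cite{sc} obtained infinitely many independent Heegner cycles by varying the CM-points. For a single discriminant and a fixed form of weight $2$, the analytic methods of Michel and Venkatesh \cite{mv} and Templier \cite{te} give non-vanishing for $|\Delta|^\delta$ characters, with a small $\delta>0$.\\

The use of Eisenstein congruences to prove non-vanishing is due to Mazur \cite{maz} and Gross \cite{gr}, and the reduction of the weight modulo a prime is familiar from Ash and Stevens \cite{as}. A single congruence gives no information when the prime divides the Eisenstein value. We instead use Steinberg's tensor product decomposition \cite{st} to produce congruences with the \emph{same} value modulo many primes $\ell\asymp k^{1/3}$. This value is too small to be divisible by all of them. The primes are selected by the digits of $k-1$ in base $\ell$, as in work on binomial coefficients \cite{gra,mrstt}. The method does not reach all discriminants in a fixed weight, nor Heegner cycles with even $k$, and we do not claim that the exponents are optimal.\\

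Section \ref{2} contains the period formula and the congruences on which everything rests. Theorems \ref{main} and \ref{indep} are proved in Section \ref{3}, and Theorem \ref{heeg} in Section \ref{4}.

\section{Definitions and Preliminaries}\label{2}

\subsection{General notation}

We write $[a,b,c]$ for $aX^2+bXY+cY^2$ and $\Gamma_\infty$ for the group of translations in $\SL_2(\Z)$. For a ring $R$, let $V_n(R)$ be the module of binary forms of degree $2n$ over $R$. The group $\GL_2(R)$ acts on it by
$$
(gF)(t):=\det(g)^nF(g^{-1}t),\qquad t\in R^2.
$$
This action respects products of forms and preserves the discriminant on $V_1(R)$.

\subsection{Quadratic forms and periods}

Let $\Delta$ be a positive non-square discriminant. We call a function $\phi$ on $\mathscr{Q}_\Delta/\SL_2(\Z)$ \emph{$k$-admissible} if
$$
\phi([a,-b,c])=\phi([a,b,c])\quad\text{and}\quad\phi(-Q)=(-1)^k\phi(Q).
$$
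This depends only on the parity of $k$. With $Q=[a,b,c]$, we set
$$
P_{k,\Delta,\phi}:=\sum_{\substack{Q\in\mathscr{Q}_\Delta\\ a>0>c}}\phi(Q)Q^{k-1}\quad\text{and}\quad E_{k,\Delta,\phi}:=\Delta^{k-\frac12}\sum_{\substack{Q\in\mathscr{Q}_\Delta/\Gamma_\infty\\ a>0}}\frac{\phi(Q)}{a^k},
$$
and we omit $\phi$ when $\phi=1$. The first sum has at most $\Delta^2$ terms, each satisfying $|a|+|b|+|c|\leq\Delta$. The following computation is due to Kohnen and Zagier. We include the proof, since their statement is phrased differently.

\begin{prop}[cf.~Theorems 4 and 5 of \cite{kz2}]\label{period}
Let $\phi$ be $k$-admissible and write $P_{k,\Delta,\phi}=\sum_jp_jX^{2k-2-j}Y^j$. Then $p_j=0$ for odd $j$ and $p_{2k-2}=-p_0$. For even $j$ we have
$$
\int_0^\infty f_{k,\Delta,\phi}(it)t^j\,dt=\begin{cases}\alpha_{k,j}p_j,&\text{if $0<j<2k-2$,}\\ \alpha_{k,j}p_j+\beta_kE_{k,\Delta,\phi},&\text{if $j=2k-2$,}\end{cases}
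$$
with non-zero constants $\alpha_{k,j}$ and $\beta_k$ that do not depend on $\Delta$ or $\phi$.
\end{prop}

\begin{proof}
The first two claims follow from the substitutions $[a,b,c]\mapsto[a,-b,c]$ and $[a,b,c]\mapsto-[c,-b,a]$.

The sum $\sum_Q|Q(it,1)|^{-k}$ is $O(t^{1-2k})$ as $t\to\infty$, and hence $O(t^{-1})$ as $t\to0$. For even $j>0$, the symmetry in $b$ therefore gives
$$
\int_0^Tf_{k,\Delta,\phi}(it)t^j\,dt=\frac{\Delta^{k-\frac12}}{4\pi}\sum_Q\phi(Q)\left(\int_\R-\int_{|t|>T}\right)\frac{t^j\,dt}{Q(it,1)^k}.
$$
By the residue theorem, the integral over $\R$ vanishes if $ac>0$, while for $ac<0$
$$
\int_\R\frac{(it-X)^{2k-2}}{Q(it,1)^k}\,dt=(-1)^k2\pi\binom{2k-2}{k-1}\sgn(a)\Delta^{\frac12-k}Q(X,1)^{k-1}.
$$
This produces the term $\alpha_{k,j}p_j$. If $j<2k-2$, the contribution of $|t|>T$ tends to $0$.

For $j=2k-2$, the integral over $|t|>T$ equals $a^{-k}T^{-1}g\big(\frac{b}{2aT},\frac{\sqrt\Delta}{2|a|T}\big)$, where
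$$
g(\xi,\delta):=\int_{|t|>1}\frac{t^{2k-2}\,dt}{((it+\xi)^2-\delta^2)^k}.
$$
The function $g$ is continuous for $0\leq\delta\leq\frac12$. For $|\xi|>\delta$ it equals minus the corresponding integral over $|t|<1$, so it is $O((1+|\xi|)^{-2k})$. The sum over a $\Gamma_\infty$-orbit is thus a Riemann sum. After removing the factor $a^{-k}$, it converges uniformly in the orbit to
$$
\int_\R g(\xi,0)\,d\xi=-\frac{2}{2k-1}\lim_{\varepsilon\to0^+}\int_{-1}^1\frac{t^{2k-2}\,dt}{(it+\varepsilon)^{2k-1}}=\frac{(-1)^k2\pi}{2k-1}.
$$
Summing over the orbits gives the term $\beta_kE_{k,\Delta,\phi}$.
\end{proof}

\begin{corollary}\label{percor}
Let $f$ be a linear combination of forms $f_{k,\Delta,\phi}$ with $k$-admissible $\phi$. Let $P$ and $E$ be the same combination of the $P_{k,\Delta,\phi}$ and $E_{k,\Delta,\phi}$.
\begin{itemize}
\item[(i)] If $f=0$, then $P$ is a multiple of $X^{2k-2}-Y^{2k-2}$.
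\item[(ii)] If $P=0$, then $E=0$.
\item[(iii)] If $k\in\{2,3\}$ and $E\neq0$, then $P(1,0)\neq0$.
\end{itemize}
\end{corollary}

\begin{proof}
Part (i) is immediate, and so is (iii), because $S_4=S_6=\{0\}$. If $P=0$, then the even period polynomial of $f$ is a multiple of $X^{2k-2}-1$. The Eichler-Shimura isomorphism then forces $f=0$, and hence $E=0$.
\end{proof}

\subsection{Good primes}

\begin{definition}\label{good}
A prime $\ell$ is \emph{good for $k$} if
$$
k-1=n_0+n_1\ell+n_2\ell^2\quad\text{with integers}\quad\frac{\ell}{10}\leq n_0,n_1,n_2\leq\frac{\ell}{6}.
$$
We then put $s_\ell:=n_0+n_1+n_2$. The product of the good primes is denoted by $\Pi_k$.
\end{definition}

A good prime satisfies $\ell\geq7$ and $\ell\geq k^{1/3}$. To count good primes, we use a special case of an equidistribution theorem based on Vinogradov's method.

\begin{prop}[Proposition 1.13 of \cite{mrstt}]\label{equi}
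Fix a smooth function $w$ on $\R^2/\Z^2$. Uniformly for $2\leq n\leq T^3$ and intervals $I\subseteq[T,2T]$, we have
$$
\sum_{\substack{\ell\in I\\ \ell\text{ prime}}}w\left(\frac n\ell,\frac n{\ell^2}\right)=\int_Iw\left(\frac nt,\frac n{t^2}\right)\frac{dt}{\log t}+O_w\left(\frac{T}{\log^2T}\right).
$$
\end{prop}

\begin{lemma}\label{many}
There is an absolute constant $c_0>0$ such that $\log\Pi_k\geq c_0k^{1/3}$ for all sufficiently large $k$.
\end{lemma}

\begin{proof}
Put $n:=k-1$, $T:=(7n)^{1/3}$, and $I:=[T,(9n)^{1/3}]$. Fix a smooth function $0\leq w\leq1$ with support in $[\frac19,\frac17]^2+\Z^2$ and mean value $w_0>0$. The $i$-th digit of $n$ in base $\ell$ is $\lfloor\ell\{n/\ell^{i+1}\}\rfloor$. So for large $k$, every prime $\ell\in I$ with $w(n/\ell,n/\ell^2)\neq0$ is good.

After the substitution $t=Ty$, the Fourier mode of $w$ of index $(a,b)\neq(0,0)$ has phase $\frac17(aT^2y^{-1}+bTy^{-2})$. Integration by parts shows that its integral over $I$ is $o(T)$. Since the Fourier series of $w$ converges absolutely, the main term in Proposition \ref{equi} is $(w_0+o(1))|I|/\log T$. Hence $I$ contains $\gg T/\log T$ good primes.
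\end{proof}

\subsection{Powers of quadratic forms modulo good primes}

For $0\leq j\leq\min\{a,b\}$, the transvectant
$$
(F,G)_{2j}:=\sum_{i=0}^{2j}(-1)^i\binom{2j}{i}\frac{\partial^{2j}F}{\partial X^{2j-i}\partial Y^i}\frac{\partial^{2j}G}{\partial X^i\partial Y^{2j-i}}
$$
is a $\GL_2$-equivariant map $V_a\otimes V_b\to V_{a+b-2j}$, defined over $\Z$. For every quadratic form $Q$, we have the classical identity
\begin{equation}\label{trans}
\left(Q^a,Q^b\right)_{2j}=(-1)^j\frac{(2j)!\,a!\,b!\,(a+b-j)!}{j!\,(a-j)!\,(b-j)!\,(a+b-2j)!}\disc(Q)^jQ^{a+b-2j}.
\end{equation}
Indeed, both sides are equivariant and homogeneous of degree $a+b$ in $Q$, so it suffices to take $Q=XY$. After putting $i=j+t$, the claim becomes Dixon's identity
$$
\sum_t(-1)^t\binom{\alpha+\beta}{\alpha+t}\binom{\beta+\gamma}{\beta+t}\binom{\gamma+\alpha}{\gamma+t}=\frac{(\alpha+\beta+\gamma)!}{\alpha!\,\beta!\,\gamma!}
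$$
for $(\alpha,\beta,\gamma)=(j,a-j,b-j)$. The constant in \eqref{trans} is a unit modulo every prime $\ell>a+b$.

The next lemma is our main tool.

\begin{lemma}\label{lower}
Let $\ell$ be good for $k$. There is a $\GL_2(\F_\ell)$-submodule $U\subseteq V_{k-1}(\F_\ell)$ that contains $Q^{k-1}$ for all $Q\in V_1(\F_\ell)$ and has the following property. For every integer $m\equiv k-1\pmod2$ with $0\leq m\leq\ell/30$, there is an equivariant linear map $\pi_m\colon U\to V_m(\F_\ell)$ such that
\begin{equation}\label{pim}
\pi_m\left(Q^{k-1}\right)=\disc(Q)^{\frac{s_\ell-m}{2}}Q^m\quad\text{for all }Q\in V_1(\F_\ell).
\end{equation}
Moreover, $\pi_m$ annihilates $X^{2k-2}$ and $Y^{2k-2}$.
\end{lemma}

\begin{proof}
Raising to the $\ell$-th power is $\F_\ell$-linear. So we have an equivariant linear map
$$
V_{n_0}(\F_\ell)\otimes V_{n_1}(\F_\ell)\otimes V_{n_2}(\F_\ell)\to V_{k-1}(\F_\ell),\qquad F_0\otimes F_1\otimes F_2\mapsto F_0F_1^\ell F_2^{\ell^2}.
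$$
As $2n_i<\ell$, it sends distinct tensors of monomials to distinct monomials, and is therefore injective. Let $U$ be its image. Then $Q^{k-1}$ lies in $U$ and corresponds to $Q^{n_0}\otimes Q^{n_1}\otimes Q^{n_2}$.

Since $s_\ell\equiv k-1\equiv m\pmod 2$, the number $j:=\frac12(n_0+n_1-n_2-m)$ is an integer. The inequalities
$$
|n_0-n_1|\leq\frac{\ell}{15}\leq n_2+m\leq\frac{\ell}{5}\leq n_0+n_1
$$
show that $0\leq j\leq\min\{n_0,n_1\}$. We can thus form the equivariant map
$$
F_0\otimes F_1\otimes F_2\mapsto\left((F_0,F_1)_{2j},F_2\right)_{2n_2}\in V_m(\F_\ell).
$$
Both $n_0+n_1$ and $2n_2+m$ are less than $\ell$. Applying \eqref{trans} twice, we see that a suitable multiple $\pi_m$ of this map satisfies \eqref{pim}. For the last claim, take $Q=X^2$ or $Q=Y^2$ and note that $s_\ell>m$.
\end{proof}

\section{Cusp Forms Associated to Real Quadratic Fields}\label{3}

We first show that a relation in weight $2k$ descends to all small weights modulo every good prime.

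\begin{lemma}\label{desc}
Let $R$ be the ring of integers of a number field, and let $\phi_i$ be $k$-admissible $R$-valued functions on $\mathscr{Q}_{\Delta_i}/\SL_2(\Z)$. Suppose that $\sum_iP_{k,\Delta_i,\phi_i}$ is a multiple of $X^{2k-2}-Y^{2k-2}$. Then, for $\ell$ and $m\geq1$ as in Lemma \ref{lower}, we have
$$
\sum_i\Delta_i^{\frac{s_\ell-m}{2}}P_{m+1,\Delta_i,\phi_i}\equiv0\pmod{\ell R}.
$$
\end{lemma}

\begin{proof}
The multiple has its coefficient in $R$. Reducing modulo $\ell$ gives an identity in $U\otimes R/\ell R$, to which we apply $\pi_m\otimes1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In case (i), put $\phi:=1$. In case (ii), put $\phi:=\chi+\overline\chi$. The class of $[a,-b,c]$ is the inverse of that of $[a,b,c]$, and the sign condition gives $\chi(-Q)=(-1)^k\overline\chi(Q)$. Hence $\phi$ is $k$-admissible and $f_{k,\Delta,\phi}=2f_{k,\Delta,\chi}$.

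Choose $m\in\{1,2\}$ with $m\equiv k-1\pmod2$. We have $E_{m+1,\Delta,\phi}\neq0$. In case (i) this is a sum of positive terms. In case (ii), the $\Gamma_\infty$-orbits of forms with $a>0$ correspond to the primitive ideals of norm $a$, so that
$$
E_{m+1,\Delta,\phi}=2\Delta^{m+\frac12}\frac{L(\chi,m+1)}{\zeta(2m+2)},
$$
which is a convergent Euler product. By Corollary \ref{percor} (iii), the algebraic integer
$$
A:=P_{m+1,\Delta,\phi}(1,0)=\sum_{\substack{Q\in\mathscr{Q}_\Delta\\ a>0>c}}\phi(Q)a^m
$$
is non-zero. All its conjugates have absolute value at most $2\Delta^4$.

Suppose that $f_{k,\Delta,\phi}=0$. By taking $C$ large, we may assume that $k$ is large. Corollary \ref{percor} (i) and Lemma \ref{desc} show that every good prime divides $\Delta$ or $A$. Thus $\Delta A/\Pi_k$ is a non-zero algebraic integer, and one of its conjugates has absolute value at least $1$. Lemma \ref{many} now gives
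$$
c_0k^{1/3}\leq\log\Pi_k\leq\log\left(2\Delta^5\right),
$$
which is impossible if $C$ is large enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lval}]
By Theorem \ref{main}, some eigenform $f$ is not orthogonal to $f_{k,\Delta,\chi}$. By unfolding (see \cite{kz2}), the inner product is a non-zero multiple of
$$
\sum_{Q\in\mathscr{Q}_\Delta/\SL_2(\Z)}\overline\chi(Q)\int_{C_Q}f(\tau)Q(\tau,1)^{k-1}d\tau,
$$
where $C_Q$ is the closed geodesic attached to $Q$. Popa's formula (\cite{po}, Theorem 6.3.1) states that the squared absolute value of this sum is a positive multiple of $L(f\times\chi,k)$. If $\chi$ is the genus character of the decomposition $\Delta=dD$, then its sign is $\sgn(D)$ and $L(f\times\chi,s)=L(f,d,s)L(f,D,s)$.
\end{proof}

For Theorem \ref{indep}, we replace the number $A$ by a determinant.

\begin{proof}[Proof of Theorem \ref{indep}]
Note that $\Lambda\geq5$. Let $\kappa$ be the least even integer with $\kappa\geq6r\log\Lambda$. Let $\mathbf{v}_i$ be the integer vector that lists all coefficients of the $r$ polynomials
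$$
\Delta_i^{r-1-j}P_{\kappa+2j,\Delta_i},\qquad0\leq j<r.
$$

We claim that $\mathbf{v}_1,\dots,\mathbf{v}_r$ are linearly independent. By Corollary \ref{percor} (ii), it is enough to show that the matrix $\big(\Delta_i^{r-1-j}E_{\kappa+2j,\Delta_i}\big)_{i,j}$ is invertible. There is one $\Gamma_\infty$-orbit of forms with $a=1$, and there are at most $2a$ for general $a>0$. After rescaling the rows, the matrix therefore becomes
$$
\left(\Delta_i^j(1+\varepsilon_{ij})\right)_{i,j}\quad\text{with}\quad0\leq\varepsilon_{ij}\leq\sum_{a\geq2}2a^{1-\kappa}\leq2^{3-\kappa}.
$$
By Lagrange interpolation, the inverse of the Vandermonde matrix $(\Delta_i^j)$ has entries of absolute value at most $(2\Lambda)^r$. Our choice of $\kappa$ ensures that $r^2(2\Lambda)^r\Lambda^r2^{3-\kappa}<1$, so the perturbed matrix is invertible as well. This proves the claim.

The entries of the $\mathbf{v}_i$ are bounded by $\Lambda^{\kappa+3r-2}\leq\Lambda^{8r\log\Lambda}$. Hence the matrix with rows $\mathbf{v}_i$ has a non-zero $r\times r$ minor $\mu\in\Z$ with
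$$
\log|\mu|\leq9(r\log\Lambda)^2.
$$

Now suppose that the $f_{k,\Delta_i}$ are linearly dependent. By Corollary \ref{percor} (i), some non-trivial combination $\sum_i\lambda_iP_{k,\Delta_i}$ is a multiple of $X^{2k-2}-Y^{2k-2}$. This is a system of linear conditions with integer coefficients, so we may take the $\lambda_i$ to be integers without a common factor. If $C$ is large, then every good prime $\ell$ satisfies $\kappa+2r\leq\ell/30$. Lemma \ref{desc}, applied with $m=\kappa+2j-1$ for $0\leq j<r$, yields
$$
\sum_{i=1}^r\lambda_i\Delta_i^{e}\,\mathbf{v}_i\equiv0\pmod\ell,\quad\text{where}\quad e:=\frac{s_\ell-\kappa+1}{2}-(r-1)>0.
$$
So $\ell$ divides $\mu\Delta_1\cdots\Delta_r$. By Lemma \ref{many}, we obtain $c_0k^{1/3}\leq10(r\log\Lambda)^2$, which is impossible if $C$ is large enough.
\end{proof}

\section{Heegner Cycles}\label{4}

We keep the notation $K$, $H$, $h$, $N$, and $\n$ from the introduction. The Heegner point $x$ corresponds to the isogeny $\C/\mathcal{O}_K\to\C/\n^{-1}$. Let $\mathcal{Y}/\Q$ be the fine moduli space of elliptic curves with a cyclic subgroup of order $N$ and a basis of the $3$-torsion, and let $\iota\colon\mathcal{Y}\to\mathcal{X}$ be its smooth compactification. The quotient of $\mathcal{Y}$ by $G:=\GL_2(\F_3)$ is $Y_0(N)$.

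The Kuga-Sato variety $W_k$ is the standard smooth compactification of the $(2k-2)$-fold fibre power of the universal elliptic curve over $\mathcal{Y}$. For each point $y$ of $\mathcal{Y}$ above $x$, take the $(k-1)$-th power of the graph of $\sqrt\Delta$ in the fibre $E_y^{2k-2}$ and apply Scholl's projector. The sum of these cycles over all $y$ is the Heegner cycle $Z_k$. It is homologically trivial and defined over $H$ (see \cite{ne1}).\\

From now on, $k>1$ is odd, $\chi\neq1$, $R:=\Z[\chi]$, and $\ell\nmid Nh\Delta$ is a good prime for $k$. For a Galois module $M$, we write $M(\chi)$ for $M\otimes_\Z R$, with $\Gal(\overline\Q/K)$ acting on $R$ through $\chi$. Galois cohomology is continuous cohomology.

\begin{lemma}\label{noinv}
Let $M$ be a finitely generated $\Z_\ell$-module with a continuous action of $\Gal(\overline\Q/\Q)$ that is unramified at the primes dividing $\Delta$. Then $H^0(K,M(\chi))=0$. If $M$ is torsion-free, then so is $H^1(K,M(\chi))$.
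\end{lemma}

\begin{proof}
For the first claim, we may assume by d\'evissage that $\ell M=0$. Let $F/\Q$ be the extension cut out by $M$. It is unramified at the primes dividing $\Delta$, so $F\cap K=\Q$. Since $\ell\nmid h$, the ring $R/\ell R$ is a product of fields, in each of which $\chi$ keeps its order.

If there were a non-zero invariant, then $\chi$ would factor through $\Gal(FK/K)=\Gal(F/\Q)$. The resulting character of $\Gal(F/\Q)$ is unramified at the primes dividing $\Delta$. It is also unramified at the other primes, because $\chi$ and $K/\Q$ are. Hence it is trivial, a contradiction.

The second claim follows by applying the first to $M/\ell M$.
\end{proof}

Let $M$ be a finitely generated $\Z_\ell$-module with a continuous action of $\GL_2(\Z_\ell)$. Through the Tate module of the universal curve, it defines a lisse sheaf $\mathcal{M}$ on $\mathcal{Y}$. We put
$$
T^i(M):=H^i_c\left(\mathcal{Y}_{\overline\Q},\mathcal{M}(1)\right)^G.
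$$
As $\ell\nmid\#G$, this is the compactly supported cohomology of the moduli stack of level $\Gamma_0(N)$, so it is unramified outside $N\ell$. Let $S$ be the set of points of $\mathcal{Y}(\overline\Q)$ above the $x^\sigma$. We have the Gysin sequence
\begin{equation}\label{gysin}
0\to T^1(M)\to H^1\left(\mathcal{X}_{\overline\Q}\setminus S,\iota_!\mathcal{M}(1)\right)^G\to\Big(\bigoplus_{y\in S}\mathcal{M}_y\Big)^G\to T^2(M).
\end{equation}

Suppose that $v=(v_y)$ is a family of vectors $v_y\in\mathcal{M}_y$, indexed by the points above $x$, which is invariant under $G$ and $\Gal(\overline\Q/H)$. Then $\sum_\sigma\sigma v\otimes\chi(\sigma)$ is $\Gal(\overline\Q/K)$-invariant. By Lemma \ref{noinv}, its image in $T^2(M)(\chi)$ vanishes. The connecting homomorphism of \eqref{gysin} therefore gives a class
$$
c(M,v)\in H^1\left(K,T^1(M)(\chi)\right),
$$
which is functorial in $(M,v)$. We use two standard instances of this construction.

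\begin{itemize}
\item[(a)] For $y$ above $x$, the quadratic form $Q_y(t):=\frac12\,t\wedge\sqrt\Delta\,t$ on the Tate module of $E_y$ is a vector of discriminant $\Delta$ in the stalk of $V_1(\Z_\ell)$. Let $M$ be a stable lattice in $V_{k-1}(\Q_\ell)$ containing the vectors $v_y:=Q_y^{k-1}$. Map $c(M,v)$ to the Galois cohomology of the cuspidal part $H^1(\mathcal{X}_{\overline\Q},\iota_*\mathcal{M}(1))\otimes\Q$ and restrict it to $H$. The result is a non-zero multiple of the $\ell$-adic Abel-Jacobi image of $Z_{k,\chi}$ (see \cite{ne1} and \cite{ne2}, Chapter II).
\item[(b)] Let $\widetilde J$ be the generalized Jacobian of $X_0(N)$ with respect to the reduced cuspidal divisor. Then $T^1(\F_\ell)=\widetilde J[\ell]$. Up to sign, the restriction of $c(\F_\ell,1)$ to $H$ is the Kummer class of $x_\chi\in\widetilde J(H)\otimes R$. Here $x_\chi$ has degree $0$ because $\chi\neq1$.
\end{itemize}

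Lemma \ref{lower} lets us pass from (a) to (b).

\begin{lemma}\label{div}
Let $A$ be $\Gm$ or $J_0(N)$, and let $\psi\colon\widetilde J\to A$ be a homomorphism over $\Q$. If $Z_{k,\chi}=0$, then $\psi(x_\chi)$ is divisible by $\ell$ in $A(H)\otimes R$.
\end{lemma}

\begin{proof}
Let $M\subseteq V_{k-1}(\Z_\ell)$ be the preimage of the submodule $U$ of Lemma \ref{lower}. It is a $\GL_2(\Z_\ell)$-stable lattice containing the $v_y=Q_y^{k-1}$. Since $k$ is odd, we may take $m=0$ in that lemma. We obtain an equivariant map $\pi_0\colon M\to\F_\ell$ that sends each $v_y$ to the unit $\Delta^{s_\ell/2}$. Consider the Galois-equivariant map
$$
\rho\colon T^1(M)\xrightarrow{\ \pi_0\ }T^1(\F_\ell)=\widetilde J[\ell]\xrightarrow{\ \psi\ }A[\ell].
$$
By (b) and the injectivity of the Kummer map, it suffices to show that $\rho$ annihilates $c(M,v)$.

Let $B\subseteq T^1(M)$ be the kernel of the map to $H^1(\mathcal{X}_{\overline\Q},\iota_*\mathcal{M}(1))\otimes\Q$. Then $T^1(M)/B$ is torsion-free. By (a), the image of $c(M,v)$ in $H^1(K,(T^1(M)/B)(\chi))$ is torsion, and so it is zero by Lemma \ref{noinv}. Thus $c(M,v)$ comes from $H^1(K,B(\chi))$, and it remains to prove that $\rho(B)=0$.

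The module $T^1(M)$ is torsion-free, because $H^0_c(\mathcal{Y}_{\overline\Q},\mathcal{M}/\ell)=0$. The space $B\otimes\Q$ comes from the stalks of $\iota_*\mathcal{M}(1)\otimes\Q$ at the cusps. By the theory of the Tate curve, each of these is isomorphic to $\Q_\ell(k)$ over $\Q(\mu_{3N})$. Hence the inertia group at $\ell$ acts on $\rho(B)$ through $\omega^k$, where $\omega$ is the cyclotomic character modulo $\ell$. We have
$$
k\equiv s_\ell+1\pmod{\ell-1}\quad\text{and}\quad2\leq s_\ell+1\leq\frac\ell2+1<\ell-1,
$$
so $\omega^k\notin\{1,\omega\}$. On the other hand, $A[\ell]$ extends to a finite flat group scheme over $\Z_\ell$. By Raynaud (\cite{ray}, Corollaire 3.4.4), the only powers of $\omega$ that can occur in it are $1$ and $\omega$. Therefore $\rho(B)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{heeg}]
We first choose $\psi$ so that $\psi(x_\chi)$ has infinite order. In case (ii), we take the projection $\widetilde J\to J_0(N)$.

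In case (i), we use the modular unit $u(\tau):=\eta(N\tau)^{24}/\eta(\tau)^{24}$. By Weil reciprocity, evaluating $u$ on divisors defines a homomorphism $\psi\colon\widetilde J\to\Gm$. The function $F(\tau):=\log\left(\im(\tau)^6|\eta(\tau)|^{24}\right)$ is $\SL_2(\Z)$-invariant, and
$$
\log|u(\tau)|=F(N\tau)-F(\tau)-6\log N.
$$
If $\tau$ represents $x^\sigma$, then the ideal classes attached to $\tau$ and $N\tau$ differ by the class of $\n$. Hence
$$
\left|\sum_\sigma\chi(\sigma)\log|u(x^\sigma)|\right|=|\chi(\n)-1|\left|\sum_\sigma\chi(\sigma)F(x^\sigma)\right|.
$$
By Kronecker's first limit formula, the last sum is a non-zero multiple of $L(\chi,1)\neq0$. So $\psi(x_\chi)$ has infinite order in this case too.

As $\zeta$ runs through the values of $\chi$, the maps $R\to\Z$, $\alpha\mapsto\operatorname{Tr}(\zeta\alpha)$, span the dual of $R\otimes\Q$. One of them therefore sends $\psi(x_\chi)$ to a point of infinite order
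$$
P=\psi\Big(\sum_\sigma t_\sigma x^\sigma\Big)\in A(H),\quad\text{where}\quad t_\sigma\in\Z,\quad|t_\sigma|\leq h,\quad\sum_\sigma t_\sigma=0.
$$
Let $\widehat h$ be the Weil height on $\Gm$, respectively a N\'eron-Tate height on $J_0(N)$. The singular moduli of discriminant $\Delta$ are algebraic integers of absolute value $e^{O(\sqrt{|\Delta|})}$. It follows that $\widehat h(P)\ll_Nh^4\sqrt{|\Delta|}$.

Now suppose that $Z_{k,\chi}=0$, and let $\Pi$ be the product of the good primes not dividing $Nh\Delta$. By Lemma \ref{div}, we have $P=\Pi P'$ for some $P'\in A(H)$ of infinite order. By the theorems of Dobrowolski \cite{do} and Masser \cite{mas}, every point of infinite order and degree at most $2h$ on $A$ has height $\gg_Nh^{-c}$, where $c$ depends only on $N$. Since $\widehat h(P)\geq\Pi\,\widehat h(P')$ and $h\leq|\Delta|$, we conclude that
$$
\log\Pi_k\leq\log\Pi+\log(Nh|\Delta|)\ll_N\log|\Delta|.
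$$
If $C_N$ is large enough, this contradicts Lemma \ref{many}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rank}]
Let $t$ be the order of $\n$ in the class group. A generator of $\n^t$ is not rational, so $N^t\geq|\Delta|/4$. Exactly $h-h/t$ characters satisfy $\chi(\n)\neq1$. By Theorem \ref{heeg}, the corresponding $Z_{k,\chi}$ are non-zero. They lie in distinct eigenspaces for $\Gal(H/K)$ and are therefore linearly independent.
\end{proof}

\end{document}
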